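\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\F{{\bf F}}
\def\Gal{{\rm Gal}}
\def\tor{{\rm tor}}
\def\cO{{\cal O}}

\newtheorem{thm}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{lem}{Lemma}

\title{Torsion points on $X_0(N)$ for every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Given two points of a smooth projective curve, one can ask whether some rational function has its only zero at the first and its only pole at the second. This happens exactly when their difference has finite order in the Jacobian. If the genus is at least two and the second point is fixed, Raynaud's theorem \cite{Ra} leaves only finitely many possibilities for the first. Listing them is a separate problem, which has been solved for few families of curves. One such family is that of the Fermat curves \cite{CTT}.

We solve it here for the modular curves $X_0(N)$. Embed $X_0(N)$ in its Jacobian $J_0(N)$ by $P\mapsto [P]-[\infty]$, and call $P$ a {\em torsion point} if its image has finite order. The cusps are torsion points, by the Manin--Drinfeld theorem. So are the hyperelliptic branch points ({\em branch points}, for short) when $X_0(N)$ has a hyperelliptic involution preserving the cusps. By Ogg \cite{Og}, this is the case for
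$$N=22,23,26,28,29,30,31,33,35,39,40,41,46,47,48,50,59,71,$$
and the only other hyperelliptic level is $37$.

Coleman, Kaskel and Ribet \cite{CKR} conjectured that there are no further torsion points when $N$ is prime. Baker \cite{Ba} and Tamagawa \cite{Ta} proved this, and Ribet and Kim \cite{RK} gave a proof based on almost rational points; see also \cite{BR}. Baker (\cite{Ba}, Prop.~4.1) applied the result to curves covering $X_0(p)$ for a prime $p\geq 23$, an argument which says nothing when all prime factors of $N$ are smaller. An individual curve of genus two can be treated by Poonen's algorithm \cite{Po}. Qiu (\cite{Qi}, section 4.2) discusses the finiteness of the set of modular curves with non-cuspidal points of this kind.

At composite level the statement has to be changed. For instance, $X_0(26)\to X_0(13)$ is totally ramified over the elliptic points of order three, and $X_0(13)$ has genus zero, so the ramification points are torsion. To describe all the exceptions, define the {\em discriminant} of a CM point $(E,C)$ to be that of the ring of endomorphisms of $E$ which preserve $C$.

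\begin{thm}
Let $N$ be any integer for which $X_0(N)$ has genus at least two. The torsion points of $X_0(N)$ are exactly

(i) the cusps;

(ii) the branch points, if $X_0(N)$ is hyperelliptic and $N\neq 37$;

(iii) for the ten levels below, the CM points of discriminant $D$, where for $N=50$ and $N=75$ one takes only those defined over $\Q(\sqrt5)$.
{\small
$$\arraycolsep=3pt
\begin{array}{c|cccccccccc}
N&26&28&40&42&50&54&63&72&75&108\\ \hline
D&-12&-12&-16&-12&-100&-108&-27&-144&-75&-108\\
\mbox{points}&4&4&4&4&2&18&8&24&2&18
\end{array}$$}
\end{thm}

We call the points in (iii) {\em sporadic}. Thus every torsion point is a cusp or a CM point. For $N>108$ it is a cusp, and this bound is sharp. If the cusps are the only torsion points of $X_0(N)$, the same is true of every modular curve covering it. This applies to $X_1(N)$, and also to $X(n)$ for all $n\geq 8$, since $X(n)$ covers $X_0(n^2)$.

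The proof uses the prime level theorem and some published tables, but no new machine computation.

\section{The Galois module generated by a torsion point}

Let $X=X_0(N)$ have genus at least two, and regard it as a subvariety of $J=J_0(N)$. Let $G=\Gal(\overline\Q/\Q)$, let $\chi$ be the cyclotomic character, and let $\chi_p$ be its $p$-adic component. Fix a torsion point $P$ which is not a branch point. We write $\Lambda$ for the subgroup of $J$ generated by the conjugates of $P$, and $\Lambda_p$ for its $p$-primary part. Put $L=\Q(\Lambda)$.

The second half of the first lemma is Ribet's observation that $P$ is almost rational \cite{RK}.

\begin{lem}
Suppose $A,B,C,D\in X$ satisfy $A+B=C+D$ in $J$. Then either $\{A,B\}=\{C,D\}$, or $X$ has a hyperelliptic involution $\iota$ and $B=\iota A$. In particular, if $Q$ is a conjugate of $P$ and $\sigma,\tau\in G$, each of the relations
$$\sigma Q+\tau Q=2Q,\qquad (\sigma-1)^2Q=0,\qquad 2(\sigma-1)Q=0$$
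implies $\sigma Q=Q$.
\end{lem}

{\em Proof.} Two distinct, linearly equivalent effective divisors of degree two span a hyperelliptic pencil. For the second assertion take $A=B=Q$. \hfill$\Box$

\smallskip

Over $\overline\Q_\ell$, the Tate module of $J$ is a sum of two-dimensional representations of determinant $\chi_\ell$. On each summand, $g+\chi(g)g^{-1}$ is multiplication by the trace of $g$. Hence, as an operator on $J_\tor$, {\em the sum $g+\chi(g)g^{-1}$ commutes with $G$.} Together with Lemma 1, this restricts $L$ severely.

\begin{lem}
In any quotient of $\Gal(L/\Q)$, an element $\sigma$ of odd order in the commutator subgroup has no conjugates other than $\sigma^{\pm1}$.
\end{lem}

{\em Proof.} Such an element lifts to an element of odd order in the commutator subgroup $H$ of $\Gal(L/\Q)$, so we may work there. Elements of $H$ lift to the kernel of $\chi$. So if $\sigma'$ is conjugate to $\sigma\in H$, then
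$$\sigma P+\sigma^{-1}P=\sigma'P+\sigma'^{-1}P.$$
If $\sigma$ fixes $P$, then so does every $\sigma'$ by Lemma 1, whence $\sigma=1$. Thus the stabilizer of $P$ in $H$ is trivial. For general $\sigma$, Lemma 1 gives $\sigma'P=\sigma^{\pm1}P$ or $\sigma^2P=\iota P$. In the first case $\sigma'=\sigma^{\pm1}$. In the second $\sigma^4=1$, so $\sigma=1$ if its order is odd. \hfill$\Box$

\smallskip

Call a prime $p$ {\em semistable} if no weight two newform occurring in $J$ has level divisible by $p^2$. Let $I$ be an inertia group at such a prime. On the torsion of order prime to $p$, every $\sigma\in I$ satisfies $(\sigma-1)^2=0$ and wild inertia acts trivially \cite{Gr}. If $p\nmid N$, all of $I$ acts trivially there.

For a newform $f$ and a place above $p$ there are two possibilities (\cite{Gr}; \cite{Ed}, Theorems 2.5 and 2.6). If $a_p(f)$ is a unit, as it is when $p$ divides the level of $f$, the $p$-adic representation restricted to $I$ is an extension of $1$ by $\chi_p$. Otherwise the residual representation is irreducible of Serre weight two, and $I$ acts on it by the fundamental characters of level two. Localizing at the maximal ideals of the Hecke algebra, we obtain a decomposition of $G$-modules
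$$J[p^\infty]=J^{\rm ord}\oplus J^{\rm ss}$$
according to these two cases. The summand $J^{\rm ord}$ has a divisible subgroup $J^\mu$ on which $I$ acts by $\chi_p$, and $I$ acts trivially on $J^{\rm ord}/J^\mu$.

\begin{Def}
The point $P$ is ordinary at a semistable prime $p$ if $\Lambda_p\subset J^{\rm ord}$.
\end{Def}

The next lemma adapts results of Coleman \cite{Co} and Tamagawa \cite{Ta}. For odd $p$ we follow sections 3 and 4 of \cite{BR}.

\begin{lem}
Suppose $P$ is ordinary at $p$. Then $I$ acts on $\Lambda$ through its cyclotomic quotient $(\Z/p)^*$, or $(\Z/4)^*$ if $p=2$, and this action is trivial or faithful. It is trivial in each of the following cases:

(a) $\Lambda_p=0$;

(b) $p\nmid N$ and $p\neq3$;

(c) $X$ has no function of degree three, and either $p\geq5$, or $p=3$ and $3\nmid N$;

(d) $p=2$, $4\nmid N$, and all conjugates of $P$ reduce to cusps.
\end{lem}

{\em Proof.} Let $Q$ be a conjugate of $P$. Case (a) follows at once from Lemma 1. In general, if $\sigma\in I$ and $\chi_p(\sigma)=1$, then $(\sigma-1)^2Q=0$, so $\sigma Q=Q$. Thus $I$ acts on $\Lambda+J^\mu$ through $\Z_p^*$. Write $\sigma_u$ for the operator attached to $u$.

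Let $U=1+2p\Z_p$, with topological generator $\gamma$. It acts trivially on the prime-to-$p$ part of $\Lambda$. So $(\sigma_\gamma-1)Q$ lies in $J^\mu$, and equals $(\gamma-1)y$ for some $y\in J^\mu$. Then $U$ fixes $Q-y$, and therefore $\sigma_uQ+\sigma_{2-u}Q=2Q$ for $u\in U$. By Lemma 1, $U$ acts trivially on $\Lambda$.

Let $p$ be odd. Averaging over $(\Z/p)^*$, write the $p$-primary part of $Q$ as $e+m$, with $e$ fixed by $I$ and $m\in\Lambda\cap J^\mu$. Since $U$ fixes $m$, we have $pm=0$. If $m=0$, then $(\sigma-1)^2Q=0$ for all $\sigma\in I$, and $I$ fixes $Q$. Suppose $m\neq0$, so that $(\Z/p)^*$ acts freely on the orbit of $Q$. If $p\geq5$ and $p\nmid N$, then $\sigma_{-1}Q+\sigma_3Q=2Q$, contradicting Lemma 1. For any $p\geq5$, the element $\sigma=\sigma_{-2}$ satisfies $(\sigma+2)(\sigma-1)^2Q=0$, that is,
$$[\sigma^3Q]+2[Q]\sim3[\sigma Q].$$
This gives a function of degree three. If $p=3$ and $3\nmid N$, such a function comes from $3[\sigma_{-1}Q]\sim3[Q]$.

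Finally let $p=2$, in case (b) or (d). Let $W$ be the ring of Witt vectors of $\overline\F_2$. Then $Q$ is a $W[i]$-point of the smooth locus of the usual model of $X$, and this locus maps to the N\'eron model of $J$. Any $\sigma\in I$ acts trivially on $W[i]/2$, so $(\sigma-1)Q$ lies in the formal group $\hat J(2W[i])$. Its double lies in $\hat J(4W[i])$, which is torsion-free. Lemma 1 now gives $\sigma Q=Q$. \hfill$\Box$

\begin{lem}
If $X$ is not hyperelliptic and $p\nmid N$, then $P$ is ordinary at $p$.
\end{lem}

{\em Proof.} Lift a generator of tame inertia to an element $s\in I$ of pro-order prime to $p$, and put $\rho=s^{p-1}$. Then $\chi(\rho)=1$, and $\rho$ acts trivially on $J^{\rm ord}$ and on the prime-to-$p$ torsion. On the Tate module of $J^{\rm ss}$ it is semisimple, with eigenvalues of exact order $p+1$. In particular $\rho^2-1$ is invertible on $J^{\rm ss}$.

Suppose that the projection $\Lambda'$ of $\Lambda$ to $J^{\rm ss}$ is nonzero. We claim that some $\tau\in G$ acts on $\Lambda'$ as $-1$. For odd $p$, take $\tau=\rho^{(p+1)/2}$. For $p=2$, let $g$ be a Frobenius element at $2$ with $\chi_2(g)=1$. In $\Gal(L/\Q)$ the element $\rho$ has order three, and it lies in the commutator subgroup by the Kronecker--Weber theorem. Since $g\rho g^{-1}\equiv\rho^2$ modulo wild inertia, Lemma 2 gives $g\rho g^{-1}=\rho^{-1}$. But $g+g^{-1}$ commutes with $\rho$ on $\Lambda'$. Hence $(g+g^{-1})(\rho-\rho^{-1})$ kills $\Lambda'$, and we can take $\tau=g^2$.

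Now $(\rho-1)(\tau+1)P=0$, that is, $\rho\tau P+\rho P=\tau P+P$. By Lemma 1, $\rho P$ is $P$ or $\tau P$. In both cases $\rho^2$ fixes the projection of $P$ to $J^{\rm ss}$. This projection is therefore zero, a contradiction. \hfill$\Box$

\smallskip

We shall also use the Eichler--Shimura relation to produce functions of small degree, in the spirit of \cite{CKR} and \cite{Ba}. Suppose $L$ is unramified at a prime $\ell\nmid2N$, and let $\phi$ be a Frobenius element at $\ell$. Reduction is injective on unramified torsion points, and $T_\ell[\infty]=(\ell+1)[\infty]$. Hence
$$T_\ell[P]\sim[\phi P]+\ell\,[\phi^{-1}P].\eqno(*)$$

\section{Background on curves of small level}

We collect the known facts that we need, and then work out their consequences for the curves of genus one. When $X_0(M)$ has genus one we denote it by $E_M$, with origin $\infty$. Valuations above $p$ are normalized by $v_p(p)=1$.

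\medskip
(0) The genus of $X_0(N)$ is at most one exactly for $N\leq21$ and $N=24,25,27$, $32,36,49$. Call any other $N$ {\em minimal} if all its proper divisors are in this list. The composite minimal levels are

-- the products of two distinct primes $\leq19$ other than $6,10,14,15,21$, together with $28,30,42$ (at these levels every prime is semistable);

-- $40,45,48,50,54,63,64,72,75,81,98,121,125,147,169,289,343,361$.

If $N$ is composite and the genus is at least two, all rational points of $X_0(N)$ are cusps \cite{Ma2}, \cite{Ke}. For $M=11,14,15,17,19,21$, the rational CM points of $E_M$ are one of discriminant $-11$ on $E_{11}$, two of discriminant $-28$ on $E_{14}$, and one of discriminant $-19$ on $E_{19}$.

\medskip
(1) For $N\neq37$, the hyperelliptic involution is induced by a matrix of determinant $d$, and a branch point $(E,C)$ has an endomorphism $\sqrt{-d}$ preserving $C$ \cite{Og}. Here $d=11,7,15,11,20,23,12$ for $N=22,28,30,33,40,46,48$ respectively. In the other cases the involution is $w_N$, and $d=N$.

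A curve $X_0(N)$ of genus at least three has a function of degree three only for $N=34,38,43,44,45,53,54,61,64,81$ \cite{HS}. For $N=169,289,343,361$ it has no non-constant function of degree $\leq4$ \cite{JP}. The composite levels of genus two are $22,26,28,50$.

\medskip
(2) Let $N=Mp$ with $p$ prime. We write $P_1,P_2\in X_0(M)$ for the images of $P\in X_0(N)$ under $z\mapsto z$ and $z\mapsto pz$. If $P$ is a non-cuspidal torsion point, so are $P_1$ and $P_2$. A non-CM point $P$ is determined by $P_1$ and $P_2$, so it is defined over $\Q(P_1,P_2)$. If $v(j(P_1))<0$ at some place, the theory of the Tate curve gives
$$v(j(P_2))=p^{\pm1}v(j(P_1)).$$

\medskip
(3) For a CM point $P=(E,C)$, let $\cO(P)$ be the order of endomorphisms preserving $C$, let $K$ be its fraction field, and let $c$ be its conductor. Then $c$ is the least common multiple of the conductors of $E$ and $E/C$, and $P$ is defined over the ring class field of $\cO(P)$. In the situation of (2), one of the orders $\cO(P_1),\cO(P_2)$ contains the other, and $\cO(P)$ is the smaller one.

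If the conductor of $E$ is prime to $p$, the $p$-isogenies from $E$ preserving it correspond to the ideals of norm $p$. If it is divisible by $p$, exactly one $p$-isogeny divides it by $p$. In both cases all other $p$-isogenies multiply it by $p$. These rules give all the counts of CM points below. They also show that
$$v_p(N)\leq\begin{cases}2v_p(c)&\mbox{if $p$ is inert in $K$,}\\ 2v_p(c)+1&\mbox{if $p$ is ramified in $K$.}\end{cases}\eqno(**)$$

\medskip
(4) If $k\mid6$ and $k^2\mid N$, the map $X_0(N)\to X_0(N/k^2)$ given by $z\mapsto kz$ is a Galois covering over ${\bf C}$. Indeed, it corresponds to the normal subgroup of $\Gamma_0(N/k^2)$ in which the upper right entry is divisible by $k$ and the lower left entry by $N/k$. We call it a {\em middle map}. Its covering transformations, like the Atkin--Lehner involutions, preserve the set of cusps and hence the set of torsion points.

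\medskip
(5) The group $J_0(n)(\Q)$ is finite for $n\leq36$ and $n=50,75,80,126$ (\cite{DE}, Theorem 3.1). Twisting newforms, we deduce that $J_0(N)(K)$ is finite in the following cases: $K=\Q(\sqrt{-3})$ and $N=14,21,28,42,63$; $K=\Q(i)$ and $N=20,40$; $K=\Q(\sqrt5)$ and $N=15,50,75$.

\medskip
(6) Equations, discriminants, isogenies and point counts of elliptic curves are taken from Cremona's tables \cite{Cr}. For $N=22,26,28,34,38,48,50,75$, the variety $J_0(N)$ is isogenous to a product of elliptic curves. The primes that occur as degrees of rational isogenies are as follows.
{\small
$$\arraycolsep=3pt
\begin{array}{c|c|c|c|c|c|c|c}
\mbox{conductor}&11&14,20,34&15,17,21,24,48&19&26&38,50&75\\ \hline
\mbox{primes}&5&2,3&2&3&3,7&3,5&2,5
\end{array}$$}%
The order of a cyclic $G$-stable subgroup of $E_M$ divides $5$ for $M=11$, divides $6$ for $M=14,20$, and divides $4$ for $M=15,21,24$.

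Let $E$ have conductor $11,14,15,17,19,21,24,26,34,38$ or $48$. Some curve isogenous to $E$ has a multiplicative prime at which its discriminant has valuation one. So if $\ell$ is odd and $E[\ell]$ is irreducible, the Galois image contains a transvection and is all of $GL_2(\F_\ell)$. A transvection has $\ell^2-1$ conjugates there. By Lemma 2, {\em such an $E[\ell]$ is never a constituent of $\Lambda$.}

\medskip
(7) For $M=14,15,17,19$, the Shimura subgroup $\Sigma\subset E_M$ is $\mu_n$ over $\Z[1/M]$, with $n=3,4,4,3$ respectively (\cite{Ma1}, II.11; \cite{LO}). So its points reduce to the origin at the prime dividing $n$. At a good prime, a point in the residue disc of a cusp of width $w$ has $v(j)=-w\,v(t)$, where $t$ is a local parameter along that cusp.

\medskip
Put $F=\Q(\mu_{12})$.

\begin{lem}
(a) The torsion points of $E_{11}(F)$ are rational.

(b) For $M=15,17$, the torsion points of $E_M(F)$ are defined over $\Q(i)$ and reduce to cusps above $2$.

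(c) For $M=14,19$, a non-cuspidal torsion point of $E_M(F)$ is a rational CM point, or has discriminant $-12$, or reduces above $3$ to a cusp of some width $w\mid M$ and has $v_3(j)=-w/2$.

(d) Let $(M,r)=(15,2)$, $(21,2)$ or $(24,3)$, and let $A\subset E_M$ be a finite $G$-stable $2$-group unramified at $r$. The irrational points of $A$ are CM points, with discriminant in $\{-15,-60,-75\}$, $\{-3,-12,-27\}$ or $\{-32\}$ respectively.

(e) A finite $G$-stable subgroup $A\subset E_{20}$ unramified at $5$ consists of cusps and points of discriminant $-16$.
\end{lem}

{\em Proof.} The primes $13$ and $37$ split completely in $F$. For $M=11,14,15,17,19$ we have $\#E_M(\F_{13})=10,18,16,16,18$. Also $\#E_{17}(\F_{37})=40$, while $E_{11}[2]$ and $E_{19}[2]$ are irreducible. So $E_M(F)_\tor$ has order at most $5,18,16,8,9$ respectively. This proves (a).

The translates of $\Sigma$ by the cusps are disjoint, since the cusps have distinct reductions. For $M=15,17$ they contain $16$ and $8$ points, which proves (b). For $M=14,19$ they contain $12$ and $6$ points. The non-cuspidal ones have $v_3(t)=1/2$, as they differ from a cusp by a nonzero point of $\mu_3$. This leaves at most $6$ and $3$ points. They are the rational CM points and the $4$, respectively $2$, points of discriminant $-12$, provided the latter are torsion. For $M=14$ that follows from (5). For $M=19$, such a point $Q$ satisfies $3[Q]=T_2[e]$ for an elliptic point $e$, and $T_2=0$ on $E_{19}$. This proves (c).

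In (d), $E_M[4]$ is ramified at $r$: use the Weil pairing if $r=2$, and $v_3(\Delta)=2$ if $M=24$. Hence $2A$ is cyclic, and $\#A\leq16$ by (6). There are $8$ rational points. It therefore suffices to exhibit $8$ torsion points with the stated discriminants over a multiquadratic field unramified at $r$. (Their orders are powers of $2$, as $E_M$ has no isogeny of odd prime degree.) For $M=15$ there are $2+2+4$ such points over $\Q(\sqrt5)$, each being determined by its two $j$-invariants. For $M=21$ there are $2+2+4$ over $\Q(\sqrt{-3})$. These are torsion by (5). For $M=24$ there are $8$ points of discriminant $-32$, defined over $\Q(\mu_8)$. They form two fibres of the middle map to $X_0(6)$, and each fibre contains a fixed point of $w_8$. Since $w_8$ has fixed points, its quotient has genus zero, so they are torsion. By (4), all $8$ points are torsion.

For (e), the curve is $y^2=(x+1)(x^2+4)$, with $v_5(\Delta)=2$. So $E_{20}[\ell]$ is ramified at $5$ for odd $\ell$. The odd part of $A$ is thus cyclic, and lies in the rational subgroup of order $3$. If the $2$-part were not killed by $2$, it would contain a half of the only rational point $(-1,0)$ of order two. But these halves have $x=-1\pm\sqrt5$. So $\#A\leq12$. By (5), the $6$ cusps and the $6$ points of discriminant $-16$, which are defined over $\Q(i)$, fill up the largest such $A$. \hfill$\Box$

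\smallskip

For $E_{27}$ and $E_{36}$ we use integrality in place of Galois theory. The function
$$s(z)=\frac1{27}\left(\frac{\eta(z)}{\eta(3z)}\right)^{12}$$
is a coordinate on $X_0(3)$, equal to $0$ and $\infty$ at the cusps and to $-1$ at the elliptic point. With $h(z)=(\eta(z)/\eta(9z))^3$ one has the classical identity
$$27s(3z)=h(z)^3+9h(z)^2+27h(z).$$

\begin{lem}
(a) If $z$ represents a non-cuspidal torsion point of $E_{36}$, then $v_2(j(6z))\geq6$, with equality only if $j(6z)=1728$.

(b) If $z$ represents a non-cuspidal torsion point of $E_{27}$, then either $s(3z)=-1$ or $v_3(s(3z)-1)>0$.
\end{lem}

{\em Proof.} Consider $y^2=x^3+1$ over $\overline\Q_p$, for $p=2,3$. Its points of order $p$ are integral. So the formal group of this equation is torsion-free, and all nonzero torsion points are integral. If $p=2$ and $x$ is a unit, the point reduces into the smooth locus of a cuspidal cubic, a group killed by $2$. Such a torsion point therefore has order two.

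The cube root of $j(6z)$ and the square root of $j(6z)-1728$ are functions on $X_0(36)$. They define an isogeny to the curve above, with $j(6z)=-1728x^3$. This gives (a).

For (b), write $s=s(3z)$. The functions $a=\frac13(\eta(3z)/\eta(9z))^4$ and $b=1+h(z)/3$ on $X_0(27)$ satisfy $a^3=s$ and $b^3=s+1$. If $x=(s^2+s+1)/(3a^2b^2)$, then
$$4x^3-1=\frac{\big((s-1)(s+2)(2s+1)\big)^2}{27s^2(s+1)^2}.$$
So we have an isogeny to $y^2=4x^3-1$, which becomes the curve above after scaling by $3$-adic units. If $s\neq-1$, the image of our point is nonzero, and so $v_3(x)\geq0$. That is, $3v_3(s^2+s+1)\geq3+2v_3(s(s+1))$. This forces $s$ to be integral and congruent to $1$. \hfill$\Box$

\section{The classification}

The main step is the following.

\begin{thm}
If $N$ is a composite minimal level, every torsion point of $X_0(N)$ is a cusp, a branch point or a sporadic point.
\end{thm}

We first deduce that the list in Theorem 1 is complete. We then prove Theorem 2, and finally check that the sporadic points are torsion. Until that last step, $P$ is a torsion point of $X_0(N)$ which is neither a cusp nor a branch point, and $N$ is composite. By (0), $P$ is not rational.

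\subsection*{Reduction to minimal levels}

We use induction on $N$, starting from Theorem 2 and the theorem of Baker and Tamagawa. If $N$ is not minimal, write $N=Mp$ with $X_0(M)$ of genus at least two. Then $M\neq37$, and $P_1,P_2$ are branch points or sporadic points. So $P$ has CM by some field $K$. At a given level, branch points and sporadic points have different CM fields, so $P_1$ and $P_2$ are of the same kind.

Suppose first that they are branch points and that $M\neq48,50$. With $d$ as in (1), there is a prime $q\geq5$, exactly dividing both $d$ and $M$, such that either $q\equiv1\pmod4$ or $d=q$. It ramifies in $K$. The conductors of $P_1$ and $P_2$, and hence that of $P$, are prime to $q$. By $(**)$ we have $q^2\nmid N$. Inertia at $q$ has order two in the ring class field of $\cO(P)$. So $P$ is ordinary at $q$, and since $q-1>2$, Lemma 3 shows that $L$ is unramified at $q$.

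If $q\equiv1\pmod4$, this contradicts genus theory, by which $\sqrt q\in\Q(j(P_1))$. Otherwise $P_1$ has discriminant $-q$ or $-4q$, and the class number is odd. The Galois group over $\Q$ of the ring class field is then generated by the inertia groups at $q$, so $P_1$ is rational. But $X_0(M)$ has no non-cuspidal rational points for these $M$, by (0) and \cite{Ma2}.

In the remaining cases $P_1$, $P_2$ and $P$ have the same discriminant $D$. Either $(M,D)$ is in the table of Theorem 1, or by (1) and $(**)$ it is $(48,-48)$ or $(50,-200)$.

Suppose $p$ splits in $K$, and let $r$ be the least prime factor of $M$. If $K=\Q(\sqrt{-2})$ and $p=3$, then $N/r=75$, where the non-cuspidal torsion points have a different CM field. In all other cases $N/r$ is at least $91$ and is divisible by $p\geq5$. By induction $X_0(N/r)$ then has no non-cuspidal torsion points. So $p$ does not split, and $(**)$ leaves only
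$$N=52,\ 78,\ 84,\ 108,\ 189.$$
For $N=108$ the point is sporadic. For $N=78$, its image on $X_0(39)$ has the wrong CM field. In the other three cases $D$ is $-12$ or $-27$, so $L=K=\Q(\sqrt{-3})$. For $N=52$ this contradicts Lemmas 4 and 3(c) at $p=3$.

For $N=84$ and $189$, the relation $(*)$ reads $T_5[P]\sim6[\bar P]$, where $\bar P$ is the conjugate of $P$. The points of $T_5[P]$ have conductor divisible by $5$. So there is a function $f$ over $K$ with polar divisor $6[\bar P]$.

If $N=189$, reduction at $2$ then gives $\#X(\F_4)\leq6\cdot5$. We count points as in \cite{Og}: there are $12$ cusps and at least $288/12=24$ supersingular points over $\F_4$. This is a contradiction.

If $N=84$, the middle map to $X_0(21)$ has group $S_3$. The fixed points of its subgroup of order three are the four points of discriminant $-12$. These are also exactly the fixed points of $w_3$. The stabilizer of a point is cyclic, so we obtain a cyclic group of order six which fixes four points, including $\bar P$, and acts freely elsewhere. As $X$ has genus $11$, the quotient has genus one. But the sum of the six translates of $f$ still has polar divisor $6[\bar P]$, so it descends to a function of degree one on the quotient. This contradiction completes the induction.

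\subsection*{The semistable minimal levels}

Let $N$ belong to the first family in (0). We begin by showing that $L\subset F$.

Let $p\geq5$ divide $N$. If $J^{\rm ss}\neq0$, then $N/p$ is $11$, $17$ or $19$, and the constituents of $J^{\rm ss}$ are the irreducible module $E_{N/p}[p]$. By (6), this does not occur in $\Lambda$. So $P$ is ordinary at $p$. Lemma 3(c) applies unless $N=22,26,28,34$ or $38$, and in those cases $\Lambda_p=0$ by (6). Thus $L$ is unramified at $p$.

Now suppose that $P$ fails to be ordinary at some prime $\ell$. Then $\Gal(L/\Q)$ has an odd irreducible two-dimensional representation in characteristic $\ell$, of Serre weight two. By what we have just shown, its conductor divides $6$. The strong form of Serre's conjecture \cite{KW} says that it arises from $S_2(\Gamma_1(6))$, which is zero. So $P$ is ordinary everywhere, and Lemma 3 shows that $LF/F$ is unramified. The root discriminant of $F$ is $\sqrt{12}$, whereas Minkowski's lower bound exceeds $3.5$ in degree $\geq8$. Hence $L\subset F$.

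When $N=Mp$ with $M=11,14,15,17$ or $19$, it follows that {\em $P_1$ and $P_2$ are not both rational}. Otherwise $P$ would be a CM point, by (2). By (0) and (3) it would be defined over $\Q(\sqrt{-7})$, $\Q(\sqrt{-11})$ or $\Q(\sqrt{-19})$ as well as over $F$, and so would be rational.

\smallskip
{\em $N$ prime to $6$.} By Lemma 3(b) and (c), $L$ is unramified at $2$ and $3$. So $L=\Q$, which is impossible.

\smallskip
{\em $N=22,33$.} The points $P_1,P_2\in E_{11}$ are rational by Lemma 5(a), which is impossible.

\smallskip
{\em $N=30,34,51$.} Take $M=15,17,17$. By Lemmas 5(b) and 3(d), $L\subset\Q(\sqrt{-3})$. Since $P_1$ and $P_2$ are also defined over $\Q(i)$, they are rational, which is impossible.

\smallskip
{\em $N=39$.} Lemma 3(b) gives $L\subset\Q(\sqrt{-3})$, so $\Lambda_3$ embeds in $J(\F_4)$. The characteristic polynomial of $T_2$ is $(x-1)(x^2+2x-1)$ \cite{LM}, so $\#J(\F_4)=224$. Thus $\Lambda_3=0$, and Lemma 3(a) gives the contradiction $L=\Q$.

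\smallskip
{\em $N=57$.} The quotient of $X$ by all the Atkin--Lehner involutions is the elliptic curve 57a, which has no rational isogeny of prime degree. As $L\subset F$, every constituent of $\Lambda$ has prime order. So $P$ maps to the origin of the quotient, whose preimages are cusps. This is a contradiction.

\smallskip
{\em $N=26$.} The constituents of $J[2]$ have order four, so $\Lambda_2=0$. By Lemma 3(a), $L=\Q(\sqrt{-3})$. The quotient $X/w_{13}$ is the elliptic curve 26b1, which has seven points over $\F_7$ and so at most seven torsion points over $L$. We know seven rational points on it: two from the cusps, one from discriminant $-4$, and two each from discriminants $-16$ and $-12$. The points of discriminant $-4$ and $-16$ on $X$ have field of definition $\Q(i)$. Hence $P$ has discriminant $-12$.

\smallskip
{\em $N=28,38,42$.} Take $M=14,19,14$ and apply Lemma 5(c). Suppose that $P$ reduces to a cusp above $3$. By (2), the cusps to which $P_1$ and $P_2$ reduce have widths in the ratio $p^{\pm1}$. For $N=38,42$ this is impossible, since $p\nmid M$. For $N=28$, the Atkin--Lehner involutions and $z\mapsto z+\frac12$ are defined over $\Q$ and together permute the cusps transitively. So we may assume that $P$ reduces to $\infty$, and then both widths are $1$, again a contradiction.

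Thus $P_1$ and $P_2$ are CM points with the same CM field, and both have discriminant $-12$. For $N=28,42$ this makes $P$ sporadic. For $N=38$ it gives a $2$-isogeny between two curves of conductor $2$, contrary to (3).

\subsection*{The other minimal levels}

When $N=Mp$ and $X_0(M)$ has genus one, let $A$ be the image of $\Lambda$ under either of the two maps $J\to E_M$. It contains the corresponding point $P_i$.

\smallskip
{\em $N=40$.} As $X_0(8)$ has genus zero, $P$ is ordinary at $5$. By Lemma 3(c), $L$ is unramified at $5$. Lemma 5(e) shows that $P_1$ and $P_2$ have discriminant $-16$, and hence so does $P$.

\smallskip
{\em $N=48$.} By (6), $\Lambda$ is a $2$-group, so it is unramified at $3$ by Lemma 3(a). The rational points of $E_{24}$ are cusps. So $P$ has discriminant $-32$ by Lemma 5(d), contradicting $(**)$.

\smallskip
{\em $N=45,63,75,147$.} Take $M=15,21,15,21$. By (6), $A$ is a $2$-group, and by Lemmas 4 and 3(b) it is unramified at $2$. If $P$ were not a CM point, Lemma 5(d) and (2) would make it rational. So $P$ has one of the discriminants in Lemma 5(d). For $N=45$ they all violate $(**)$. For $N=63$ only $-27$ is allowed, and $P$ is sporadic.

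For $N=147$, the point $P$ is defined over $\Q(\sqrt{-3})$. The curve $E_{49}$ has $14$ points over $\F_{13}$ and $20$ over $\F_{19}$. So its only torsion points over $\Q(\sqrt{-3})$ are its two rational cusps, a contradiction.

For $N=75$, the discriminant is $-75$ by $(**)$, so $L\subset\Q(\sqrt5,\sqrt{-3})$. No factor of $J$ has a $3$-isogeny, so $\Lambda_3=0$. By Lemma 3(a), $P$ is defined over $\Q(\sqrt5)$, and hence is sporadic.

\smallskip
{\em $N=121$.} By Lemmas 4 and 3(b), $L$ is unramified at $2$ and $5$. The module $E_{11}[2]$ is irreducible and ramified at $2$, and $E_{11}[5]=\Z/5\oplus\mu_5$. With (6), this gives $A\subset E_{11}(\Q)$. So $P$ is rational or has discriminant $-11$, and the latter violates $(**)$.

\smallskip
{\em $N=98$.} Take $M=14$. By (6), the order of $A$ has no prime factor $\geq5$. By Lemmas 4 and 3(c), $A$ is unramified at $3$. Since $E_{14}[3]=\Z/3\oplus\mu_3$, the $3$-part of $A$ is rational by (6). The only newform of odd level is that of $E_{49}$, with $a_2=1$. So $P$ is ordinary at $2$, and $\sqrt2\notin L$ by Lemma 3. On the model $y^2=(x-1)(4x^2+5x+23)$ of $E_{14}$, the halves of $(1,0)$ have $x=1\pm2\sqrt2$. As in Lemma 5(e), the $2$-part of $A$ lies in $E_{14}[2]$. Thus $P_1$ and $P_2$ are defined over $k=\Q(\sqrt{-7})$.

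Suppose $P$ has CM by $K$. A singular modulus of degree two is real, so the curves in $P_1$ and $P_2$ have class number one. In particular all conductors are prime to $7$, and $(**)$ shows that $7$ splits in $K$. The $7$-isogeny in $P_1$ then singles out a prime of $K$ above $7$. This forces $K\subset k$, which is absurd.

So $P$ is not a CM point, and it is defined over $k$. Consider its two images on $E_{49}$. This curve has $8$ points over $\F_{11}$ and $36$ over $\F_{25}$, so $E_{49}(k)_\tor=E_{49}[2]$. Fix a prime of $k$ above $2$. The completion is $\Q_2$ and the reduction is ordinary. Hence the two non-cuspidal points of $E_{49}[2]$ reduce to the cusps $\infty$ and $0$, with $v_2(t)=1$. They have $v_2(j)=-1$ and $-49$. This contradicts (2), which requires a ratio $2^{\pm1}$.

\smallskip
{\em $N=50$.} In this paragraph we allow $P$ to be a cusp. The quotients $E=X/w_2$ and $E'=X/w_{25}$ are the curves 50a1 and 50b1, of discriminants $-2\cdot5^4$ and $-2^5\cdot5^2$. Their $2$-torsion is irreducible, with field containing $\sqrt{-2}$. As $X_0(25)$ has genus zero, $P$ is ordinary at $2$, so $\sqrt{-2}\notin L$ by Lemma 3. Hence $\Lambda_2=0$, the field $L$ is unramified at $2$, and $\Lambda$ embeds in $E\times E'$. For odd $\ell$, the modules $E[\ell]$ and $E'[\ell]$ are ramified at $2$, except for $E'[5]$. The latter is a non-split extension of $\mu_5$ by $\Z/5$. An element of order five in its Galois group has four conjugates, so its field is not contained in $L$, by Lemma 2. Thus the images of $\Lambda$ are cyclic, and lie in the unique $G$-stable subgroups $B\subset E$ and $B'\subset E'$ of order $15$. Here $B[3]$ and $B'[5]$ are rational, and $B'[3]$ is defined over $\Q(\sqrt5)$. The character of $B[5]$ is unramified outside $5$, so $L\subset\Q(\mu_5)$. Some cusps generate $\Q(\mu_5)$, so this character has order four.

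Reduction above $11$ now embeds the set of torsion points other than branch points into $X(\F_{11})$, which has $18$ elements. There are $12$ cusps, so at most $6$ other points. If one of these had degree four, its Galois orbit would be the only such orbit among them. The Atkin--Lehner group would preserve this orbit and commute with the cyclic Galois action, so one of its three involutions would fix all four points. But $w_2$ and $w_{25}$ have two fixed points each, and $w_{50}$ fixes only branch points. So our non-cuspidal point $P$ is defined over $\Q(\sqrt5)$, and its image in $E$ lies in $B[3]$. At most six points of $X$ lie over $B[3]$. They are the four rational cusps and the two sporadic points constructed below.

\smallskip
{\em $N=54$.} Let $z$ represent $P$. By Lemma 6(b), each of $s_1=s(3z)$ and $s_2=s(6z)$ is either equal to $-1$ or congruent to $1$ at a fixed place above $3$. Ramanujan's modular equation (\cite{Be}, Chapter 25, Entry 51) says that suitable sixth roots $\alpha,\beta$ of $s_1,s_2$ satisfy
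$$3\left(\alpha\beta+\frac1{\alpha\beta}\right)=\frac{\alpha^3}{\beta^3}+\frac{\beta^3}{\alpha^3}.$$
Hence $s_1\equiv-s_2$, and one of the two equals $-1$. The corresponding $P_i$ lies over the elliptic point of $X_0(3)$ under the middle map, so it has discriminant $-27$. As $2$ is inert, the other has discriminant $-108$, and so does $P$.

\smallskip
{\em $N=81$.} By Lemma 6(b), $s(3z)$ and $s(9z)$ are $3$-adic units. The number $h=h(3z)$ satisfies $h^4=3^6s(3z)s(9z)$, so $v_3(h)=3/2$. Then $27s(9z)=h^3+9h^2+27h$ has valuation at least $9/2$, a contradiction.

\smallskip
{\em $N=72$.} By Lemma 6(a), both $j(6z)$ and $j(12z)$ have $2$-adic valuation at least $6$. The parametrization of $X_0(2)$ gives
$$j(6z)=\frac{(t+256)^3}{t^2},\qquad j(12z)=\frac{(t+16)^3}{t}$$
for some $t$. If $v_2(t)<6$, the first has valuation $v_2(t)$. If $v_2(t)>6$, the second has valuation $12-v_2(t)$. So $v_2(t)=6$, both valuations are $6$, and both invariants are $1728$. Thus $P$ has CM by $\Q(i)$, with conductor dividing $6$. By $(**)$ its discriminant is $-144$.

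\smallskip
{\em $N=64$.} This curve is the Fermat quartic (see \cite{OS}). It has no elliptic points, so a multiple of the canonical class is supported on the cusps. Each of the twelve points $Q$ with $xyz=0$ is therefore torsion, since $4[Q]$ is canonical. By \cite{CTT}, no other point differs from these by a torsion class. They must then be the twelve cusps of $X_0(64)$.

\smallskip
{\em $N=125,169,289,343,361$.} By Lemmas 4 and 3(c), $L$ is unramified at $3$, so
$$T_3[P]\sim[\phi P]+3[\phi^{-1}P].$$
The two divisors are distinct. Otherwise the Galois orbit of $P$ would be closed under $3$-isogenies, and hence infinite. So $X$ has a non-constant function of degree at most four. By (1), $N=125$ and the divisors have disjoint supports.

The curve $X_0(125)$ has genus $8$, and its quotient by $w_{125}$ has genus $2$. Since $8>2\cdot2+3$, the Castelnuovo--Severi inequality shows that our function factors through this quotient. So $[\phi P]+3[\phi^{-1}P]$ is a pull-back, which forces $\phi P=\phi^{-1}P$ to be fixed by $w_{125}$. Then $\cO(P)$ contains $\sqrt{-125}$, and $3$ splits in it. By complex multiplication, $\phi P$ occurs in $T_3[P]$. This contradicts disjointness, and Theorem 2 is proved.

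\subsection*{The sporadic points are torsion}

For $N=26$ and $42$, a point of discriminant $-12$ is specified by the direction of its $2$-isogeny and by a prime above $13$ or $7$. So there are four. For $N=26$, two of them are totally ramified over $X_0(13)$, and the other two are their images under $w_2$. Hence they are torsion.

For $N=28,40,63,72,108$, the sporadic points are the preimages of the elliptic points under the middle maps to levels $7,10,7,2,3$. These maps have degrees $6,4,12,48,54$, which gives the numbers in the table. For $N=28,40,42,63$, the points are defined over their CM field, so they are torsion by (5).

For $N=50$, let $E$ be one of the two curves with CM by $\Z[5i]$. Let $C$ be the sum of the kernels of $5i$ and of the prime above $2$. For $N=75$, let $E$ be one of the two curves of discriminant $-75$, and let $C$ be the kernel of $\sqrt{-75}$. In both cases $C$ is canonically attached to $E$. So $(E,C)$ is defined over $\Q(j(E))=\Q(\sqrt5)$, and it is torsion by (5).

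For $N=50$ we saw above that there is no room for further points. For $N=75$, a point of discriminant $-75$ amounts to an ordered pair of distinct subgroups of order five in the curve with $j=0$, modulo automorphisms. Their ratio is a nontrivial element of $\F_{25}^*/\F_5^*\simeq\Z/6$, and it is inverted by any Galois element which moves $\sqrt{-3}$. For a point over $\Q(\sqrt5)$ it must have order two, which leaves $6/3=2$ points.

For $N=72$ and $108$, put $e=2$ and $3$ respectively. The group of the middle map to $X_0(e)$ is the product of an abelian group with $A_4$, respectively $S_3$. The stabilizer of a sporadic point $P$ in this group has order $e$, so it has at most $3$, respectively $2$, conjugates. It therefore fixes at least $8$, respectively $9$, points. The genus of $X$ is $5$, respectively $10$, and the Hurwitz formula shows that the quotient $Y$ of $X$ by this stabilizer has genus at most one.

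The involution $w_N$ lies over $w_e$, which fixes the elliptic point of $X_0(e)$. So adjoining $w_N$ to the group enlarges the stabilizer of $P$ to a cyclic group of order $2e$. This induces an involution of $Y$ with a fixed point, whose quotient has genus zero. Hence $2e[P]$ is linearly equivalent to a sum of cusps, and $P$ is torsion.

Finally, the points of discriminant $-108$ on $X_0(54)$ form two fibres, of nine points each, of the middle map to $X_0(6)$. By (3), each is the image of a sporadic point of $X_0(108)$ under one of the two maps in (2). So they too are torsion, and Theorem 1 is proved.

\begin{thebibliography}{CKR}
\small
\bibitem[Ba]{Ba} M. Baker, Torsion points on modular curves, Invent. Math. 140 (2000).
\bibitem[BR]{BR} M. Baker and K. Ribet, Galois theory and torsion points on curves, J. Th\'eor. Nombres Bordeaux 15 (2003).
\bibitem[Be]{Be} B. Berndt, Ramanujan's Notebooks, Part IV, Springer, 1994.
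\bibitem[Co]{Co} R. Coleman, Ramified torsion points on curves, Duke Math. J. 54 (1987).
\bibitem[CKR]{CKR} R. Coleman, B. Kaskel and K. Ribet, Torsion points on $X_0(N)$, Proc. Sympos. Pure Math. 66 (1999).
\bibitem[CTT]{CTT} R. Coleman, A. Tamagawa and P. Tzermias, The cuspidal torsion packet on the Fermat curve, J. reine angew. Math. 496 (1998).
\bibitem[Cr]{Cr} J. Cremona, Algorithms for Modular Elliptic Curves, 2nd ed., Cambridge, 1997.
\bibitem[DE]{DE} M. Derickx, A. Etropolski, M. van Hoeij, J. Morrow and D. Zureick-Brown, Sporadic cubic torsion, Algebra Number Theory 15 (2021).
\bibitem[Ed]{Ed} B. Edixhoven, The weight in Serre's conjectures on modular forms, Invent. Math. 109 (1992).
\bibitem[Gr]{Gr} A. Grothendieck, Mod\`eles de N\'eron et monodromie, SGA 7 I, Expos\'e IX.
\bibitem[HS]{HS} Y. Hasegawa and M. Shimura, Trigonal modular curves, Acta Arith. 88 (1999).
\bibitem[JP]{JP} D. Jeon and E. Park, Tetragonal modular curves, Acta Arith. 120 (2005).
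\bibitem[Ke]{Ke} M. Kenku, On the modular curves $X_0(125)$, $X_1(25)$ and $X_1(49)$, J. London Math. Soc. 23 (1981).
\bibitem[KW]{KW} C. Khare and J.-P. Wintenberger, Serre's modularity conjecture I, II; M. Kisin, Modularity of 2-adic Barsotti--Tate representations; Invent. Math. 178 (2009).
\bibitem[LO]{LO} S. Ling and J. Oesterl\'e, The Shimura subgroup of $J_0(N)$, Ast\'erisque 196--197 (1991).
\bibitem[LM]{LM} The LMFDB Collaboration, The L-functions and modular forms database, newspace 39.2.a.
\bibitem[Ma1]{Ma1} B. Mazur, Modular curves and the Eisenstein ideal, Publ. Math. IH\'ES 47 (1977).
\bibitem[Ma2]{Ma2} B. Mazur, Rational isogenies of prime degree, Invent. Math. 44 (1978).
\bibitem[Og]{Og} A. Ogg, Hyperelliptic modular curves, Bull. Soc. Math. France 102 (1974).
\bibitem[OS]{OS} E. Ozman and S. Siksek, Quadratic points on modular curves, Math. Comp. 88 (2019).
\bibitem[Po]{Po} B. Poonen, Computing torsion points on curves, Experiment. Math. 10 (2001).
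\bibitem[Qi]{Qi} C. Qiu, Faber--Pandharipande cycle, real multiplication and torsion points, arXiv:2409.08989.
\bibitem[Ra]{Ra} M. Raynaud, Courbes sur une vari\'et\'e ab\'elienne et points de torsion, Invent. Math. 71 (1983).
\bibitem[RK]{RK} K. Ribet and M. Kim, Torsion points on modular curves and Galois theory, arXiv:math/0305281.
\bibitem[Ta]{Ta} A. Tamagawa, Ramification of torsion points on curves with ordinary semistable Jacobian varieties, Duke Math. J. 106 (2001).
\end{thebibliography}

\end{document}
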